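\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cc}{\mathbf{c}}
\newcommand{\HH}{\mathscr{H}^{n-1}}
\newcommand{\MM}{\mathcal{M}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title[Flexibility of Serrin's problem]{Flexibility of Serrin's overdetermined problem\\ for fully nonlinear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Serrin's theorem holds for weak solutions in Lipschitz domains, and it holds for rotation invariant fully nonlinear operators in smooth domains. We show that these two extensions cannot be combined. For every convex or concave, homogeneous, rotation invariant, uniformly elliptic operator that is not a function of the Laplacian, the weak problem obeys an $h$-principle: a smooth domain is a $C^1$ limit of solutions if and only if it satisfies one pointwise inequality. In particular, Pucci's operators admit $C^1$ solutions of every topological type.

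In dimensions two and three we also find the exact threshold. If the normal has modulus of continuity $|\log r|^{-\gamma}$, rigidity holds for $\gamma>1/2$ and fails for $\gamma=1/2$. For the planar Monge--Amp\`ere equation, three singular boundary points are enough to destroy rigidity.
\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$ and let $\Omega\subset\R^n$ be a bounded domain with inner normal $\nu$. We study the overdetermined problem
\begin{equation}\label{serrin}
F(D^2u)=-1\ \text{in }\Omega,\qquad u=0\ \text{on }\partial\Omega,\qquad \partial_\nu u=\cc>0\ \text{on }\partial\Omega .
\end{equation}
Here $\MM^\pm$ denote Pucci's operators with constants $0<\lambda\le\Lambda$, and we assume throughout that
\begin{itemize}
\item[(F1)] $\MM^-(M-M')\le F(M)-F(M')\le \MM^+(M-M')$;
\item[(F2)] $F(tOMO^T)=tF(M)$ for all $t\ge0$ and $O\in O(n)$;
\item[(F3)] $F$ is convex (we then set $\sigma=1$) or concave ($\sigma=-1$).
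\end{itemize}
We call $F$ \emph{genuinely nonlinear} if $F(M)$ is not a function of $\tr M$. The main examples are $\MM^+$ and $\MM^-$ with $\lambda<\Lambda$.

If $\Omega$ is Lipschitz, the first two conditions in \eqref{serrin} determine a unique positive function $u_\Omega\in C^2(\Omega)\cap C(\overline\Omega)$, which we extend by zero. Since $F$ is homogeneous of degree one, it acts on matrix-valued measures by $F(\mu)=F(d\mu/d|\mu|)\,|\mu|$, see \cite{GS}. Put $\kappa=F(e\otimes e)$, where $e$ is any unit vector. We say that $\Omega$ is a \emph{weak Serrin domain} with constant $\cc$ if the distributional Hessian of $u=u_\Omega$ is a finite measure on $\R^n$ and
\begin{equation}\label{weak}
F(D^2u)=\kappa\,\cc\,\HH|_{\partial\Omega}-\mathbf 1_\Omega\,dx .
\end{equation}
For $F=\tr$, this is the equation studied by Figalli and Zhang \cite{FZ}.

\subsection{Serrin's Theorem}
For the Laplacian in a $C^2$ domain, Serrin \cite{Se} proved that \eqref{serrin} is solvable only in a ball, and Weinberger \cite{We} gave a second proof. Serrin's corner lemma is not available for operators like $\MM^\pm$. After partial results of Birindelli--Demengel \cite{BD} and Silvestre--Sirakov \cite{SS}, this obstacle was recently removed by Sirakov.

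\begin{thm}[{\cite[Theorem 1.2 and Remark 1.3]{Si}}]\label{thm:smooth}
If $\partial\Omega$ is of class $C^{1,\alpha}$ for some $\alpha>0$ and \eqref{serrin} has a solution, then $\Omega$ is a ball.
\end{thm}

The analogous statement for Hessian equations in smooth domains is due to Brandolini, Nitsch, Salani and Trombetti \cite{BNST}.

\subsection{Serrin's Theorem in rough domains}
Prajapat \cite{Pr} showed that the theorem for the Laplacian survives one corner, answering a question of Berestycki. Huang, Li and Li \cite[Question 7.1]{HLL} asked whether it holds for weak solutions in Lipschitz domains. Figalli and Zhang \cite{FZ} proved that it does, and more generally that it holds for indecomposable sets of finite perimeter with a uniform upper density bound. Further proofs and anisotropic versions appeared in \cite{DZ,FZ2}, and Domingo-Pasarin and Ros-Oton \cite{DR} showed that Lipschitz free boundaries of weak solutions are smooth. Without the density bound there are counterexamples \cite{Zh}, related to the pseudospheres of Lewis and Vogel \cite{LV}. By \cite{FZ}, none of them is Lipschitz.

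All these results concern equations in divergence form. In view of Theorem~\ref{thm:smooth}, it is natural to ask:

\smallskip
\noindent{\it Is every Lipschitz weak Serrin domain a ball, for every rotation invariant operator $F$?}

\subsection{Main results}
The answer is negative for every genuinely nonlinear $F$, and we can describe the closure of the set of solutions. For $\gamma>0$, let $\mathscr C_\gamma$ be the class of bounded $C^1$ domains whose normal satisfies, for some $C$,
$$
|\nu(x)-\nu(y)|\le C\,\big|\log|x-y|\big|^{-\gamma}\qquad\text{whenever }|x-y|\le 1/2 .
$$

\begin{thm}\label{thm:flex}
Let $F$ be genuinely nonlinear, let $\Omega_0$ be a bounded $C^2$ domain, and let $\cc>0$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\sigma\big(\cc-|\nabla u_{\Omega_0}|\big)\ge0$ on $\partial\Omega_0$.
\item[(ii)] There are $C^1$ diffeomorphisms $\Psi_j$ of $\R^n$ with $\|\Psi_j-\mathrm{id}\|_{C^1}\to0$ such that each $\Psi_j(\Omega_0)$ is a weak Serrin domain with constant $\cc$.
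\end{enumerate}
Moreover, the domains $\Omega=\Psi_j(\Omega_0)$ can be chosen in $\mathscr C_{1/2}$, with $u_\Omega$ Lipschitz, comparable to $\dist(\cdot,\R^n\setminus\Omega)$, and satisfying
\begin{equation}\label{pointwise}
u_\Omega(x)=\cc\,\nu(z)\cdot(x-z)+o(|x-z|)\quad\text{as }\Omega\ni x\to z,\qquad\text{for $\HH$-a.e. }z\in\partial\Omega .
\end{equation}
\end{thm}

Every $\Omega_0$ satisfies (i) for a suitable $\cc$. Hence \emph{every} smooth bounded domain is a $C^1$ limit of weak Serrin domains. Condition (i) plays the role that shortness plays in the Nash--Kuiper theorem.

If $F$ is a function of the trace, then \eqref{weak} is, up to a constant factor, the equation of \cite{FZ}. We therefore obtain the following characterization.

\begin{cor}
Under {\rm(F1)--(F3)}, all Lipschitz weak Serrin domains are balls if and only if $F$ is a function of the trace.
\end{cor}

Our second theorem says where rigidity returns.

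\begin{thm}\label{thm:rigid}
Let $\gamma>\max\big\{\frac12,\frac{n-2}{n-1}\big\}$. Then every weak Serrin domain in $\mathscr C_\gamma$ is a ball.
\end{thm}

\begin{rem}
For $n=2,3$ and genuinely nonlinear $F$, the two theorems show that Serrin's theorem holds in $\mathscr C_\gamma$ exactly when $\gamma>1/2$. The threshold lies strictly below the Dini range $\gamma>1$, where $\nabla u_\Omega$ is continuous a priori. For $n\ge4$ we do not know what happens when $\frac12<\gamma\le\frac{n-2}{n-1}$.
\end{rem}

\begin{rem}
The mechanism behind Theorem~\ref{thm:flex} is as follows. Wrinkle a flat boundary with slope $\epsilon$. For the Laplacian, the mean of $\partial_\nu u$ changes only at order $\epsilon^2$. For a genuinely nonlinear operator it changes at order $\epsilon$, with the sign $\sigma$. If we add wrinkles of slope $1/k$ at the $k$-th scale, their effect on $\partial_\nu u$ accumulates like $\sum 1/k=\infty$. Their effect on the normal has mean zero, and its variance is controlled by $\sum1/k^2<\infty$.

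The idea of iterating a periodic solution with nonzero mean drift, together with a stopping time, is due to Wolff \cite{Wo1,Wo2}. Here the scales must have a fixed ratio, and $\partial_\nu u$ must be driven to an exact value although it can be pushed in one direction only. We achieve this by making each wrinkle, and each error, proportional to the local distance from the target.
\end{rem}

\begin{rem}
Theorem~\ref{thm:flex} applies to operators arbitrarily close to the Laplacian. Together with Theorem~\ref{thm:smooth}, it shows that a $C^1$ free boundary of a Lipschitz, nondegenerate weak solution need not be $C^{1,\alpha}$. So the regularity theorem of \cite{DR} has no analogue for Pucci's operators.
\end{rem}

Section~\ref{sec:prelim} collects the tools we need. Theorem~\ref{thm:flex} is proved in Section~\ref{sec:flex} and Theorem~\ref{thm:rigid} in Section~\ref{sec:rigid}. In Section~\ref{sec:MA} we turn to the planar Monge--Amp\`ere equation, for which finitely many singular points already produce counterexamples.

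\section{Preliminary results}\label{sec:prelim}

We use freely the interior theory in \cite{CC} and the $C^{1,\alpha}$ regularity up to a $C^2$ boundary \cite{SS2}. We write $v\in\mathcal S(t)$ if $\MM^-(D^2v)\le t$ and $\MM^+(D^2v)\ge-t$. The difference of two solutions of the same equation $F(D^2u)=f$ belongs to $\mathcal S(0)$. Applying this to difference quotients gives
\begin{equation}\label{gradmax}
\sup_\Omega|\nabla u_\Omega|=\max_{\partial\Omega}|\nabla u_\Omega|\qquad\text{if $\Omega$ is of class }C^2 .
\end{equation}

We need three more published facts. The constants in them depend only on $n,\lambda,\Lambda$ unless stated otherwise.

\smallskip
\noindent(P1) \emph{Barrier on a cone} \cite{Mi}. There are $\alpha_0\in(0,1)$ and a $C^2$ function $\psi$ on $\{y_n>-|y|/2\}$ with $|y|^{\alpha_0}\le\psi\le C|y|^{\alpha_0}$ and $\MM^+(D^2\psi)\le0$.

\smallskip
The powers $\psi^t$ with $0<t<1$ are again supersolutions. Comparison with small multiples of $\psi$ gives a Phragm\'en--Lindel\"of principle: if $v\in\mathcal S(0)$ in $\R^n_+$ vanishes on the boundary and is $o(|y|^{\alpha_0})$ at infinity, then $v=0$. We fix $\alpha\in(0,\alpha_0)$ smaller than the exponent in Krylov's boundary estimate.

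\smallskip
\noindent(P2) \emph{Pointwise boundary estimate} \cite{LZ}. Suppose $0\in\partial D$ and $D\cap B_1$ is the region above a graph with $C^2$ norm at most $R$. Let $v\in\mathcal S(1)$ be continuous up to the boundary, with $|v|\le1$ in $D\cap B_1$ and $|v|\le|y|^{1+\alpha}$ on $\partial D\cap B_1$. Then
$$
|\nabla v(0)|\le C(R),\qquad |v(y)-\nabla v(0)\cdot y|\le C(R)|y|^{1+\alpha}\quad\text{in }D\cap B_1 .
$$

\noindent(P3) \emph{One-step improvement} \cite[Section 3]{LZ}. There are $\theta\in(0,1/2)$ and $\epsilon_0>0$ with the following property. Suppose $0\in\partial D$ and $B_1\cap\{y_n>\epsilon_0\}\subset D\cap B_1\subset\{y_n>-\epsilon_0\}$. Let $v\in\mathcal S(\epsilon_0)$ be continuous up to the boundary, with $|v|\le1$ in $D\cap B_1$ and $|v|\le\epsilon_0$ on $\partial D\cap B_1$. Then $|v-ay_n|\le\theta/8$ in $D\cap B_\theta$ for some $|a|\le C$.

\smallskip
Genuine nonlinearity enters through the next lemma, where $M^\circ$ is the traceless part of $M$.

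\begin{lem}\label{lem:coercive}
If $F$ is genuinely nonlinear, there are $a_0,a_1>0$ such that
$$\sigma\big(F(M)-a_0\tr M\big)\ge a_1|M^\circ|\qquad\text{for all }M .$$
\end{lem}

\begin{proof}
Replacing $F$ by $-F(-\,\cdot)$ if necessary, we may assume that $F$ is convex. Then $F(M)=\max_{P\in\mathcal A}P:M$, where $\mathcal A$ is a compact $O(n)$-invariant set of positive matrices. By assumption $\mathcal A$ contains a non-scalar $P$. With $a_0=\tr P/n$ we have
$$F(M)-a_0\tr M\ge\max_{O\in O(n)}OP^\circ O^T:M^\circ .$$
Suppose $M^\circ\neq0$. The function of $O$ on the right has mean zero. It is not constant, as one sees by diagonalizing both matrices and permuting the eigenvalues. Hence its maximum is positive, and the claim follows by compactness and homogeneity.
\end{proof}

Next we relate \eqref{weak} to the pointwise Neumann condition.

\begin{lem}\label{lem:weak}
Let $\Omega$ be a bounded Lipschitz domain and $u=u_\Omega$.
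\begin{enumerate}
\item[(1)] If $u\in W^{2,1}(\Omega)$, then for $\HH$-a.e.\ $z\in\partial\Omega$ there is $g(z)\ge0$ such that $u(z+ry)/r\to g(z)(\nu(z)\cdot y)_+$ in $L^1_{\rm loc}$ as $r\to0$, and
$$D^2u=D^2u|_\Omega\,dx+g\,\nu\otimes\nu\,\HH|_{\partial\Omega}.$$
In particular, \eqref{weak} holds if and only if $g=\cc$ a.e.
\item[(2)] If $F$ is genuinely nonlinear and $u$ is Lipschitz, then $u\in W^{2,1}(\Omega)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $\nabla u\in BV(\R^n)$, and the part of $D^2u$ on $\partial\Omega$ is $\xi\otimes\nu\,\HH$, where $\xi$ is the inner trace of $\nabla u$ \cite[Chapter 3]{AFP}. At a.e.\ $z$, the gradients of $u(z+r\,\cdot)/r$ converge in $L^1_{\rm loc}$ to $\xi\mathbf 1_{\{\nu\cdot y>0\}}$. These functions vanish on a fixed ball, so they converge as well, by Poincar\'e's inequality. The limit is nonnegative and vanishes on $\{\nu\cdot y<0\}$. This forces $\xi=g\nu$ with $g\ge0$.

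(2) By Lemma~\ref{lem:coercive}, $a_1|(D^2u)^\circ|\le\sigma(-1-a_0\Delta u)$ in $\Omega$. Exhaust $\Omega$ by smooth domains of bounded perimeter. By the divergence theorem, the right-hand side has bounded integral over them. Since it is nonnegative, both $\Delta u$ and $(D^2u)^\circ$ are integrable.
\end{proof}

Finally we introduce the building block of the construction. Let $W$ be the bounded solution of
$$F(D^2W)=0\ \text{ in }\R^n_+,\qquad W=-\sin(2\pi y_1)\ \text{ on }\{y_n=0\}.$$
It exists by Perron's method and is unique by the Phragm\'en--Lindel\"of principle. Hence it depends only on $(y_1,y_n)$ and is $1$-periodic in $y_1$. The function $\beta(t)=\partial_nW(te_1)$ is $1$-periodic and of class $C^\alpha$.

\begin{lem}\label{lem:drift}
If $F$ is genuinely nonlinear, then $\sigma\int_0^1\beta\,dt>0$.
\end{lem}

\begin{proof}
Let $w(s)=\sigma\int_0^1W(te_1+se_n)\,dt$. By Lemma~\ref{lem:coercive} and periodicity,
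$$-a_0w''(s)\ge a_1\int_0^1|(D^2W)^\circ|(te_1+se_n)\,dt .$$
So $w$ is concave and bounded, and $w'$ decreases to $0$. If $w'(0)=0$, then $w$ is constant and $(D^2W)^\circ=0$. The equation then gives $D^2W=0$, which contradicts the boundary condition.
\end{proof}

\section{Proof of Theorem~\ref{thm:flex}}\label{sec:flex}

Write $\Gamma=\partial\Omega_0$ and $u_0=u_{\Omega_0}$. We start with the short implication.

\begin{proof}[Proof that {\rm(ii)} implies {\rm(i)}]
Let $\Omega_j=\Psi_j(\Omega_0)$. By comparison with inner and outer parallel domains of $\Omega_0$, we have $u_{\Omega_j}\to u_0$ uniformly. Also $\HH|_{\partial\Omega_j}\rightharpoonup\HH|_\Gamma$. Fix $p\in\Gamma$. By (F2) and (F3) there is a matrix $P$ such that $\sigma(F(M)-P:M)\ge0$ for all $M$, with equality at $M=\nu(p)\otimes\nu(p)$. Then \eqref{weak} gives
$$\sigma\big(\kappa\cc\,\HH|_{\partial\Omega_j}-\mathbf 1_{\Omega_j}dx-P:D^2u_{\Omega_j}\big)\ge0 .$$
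We pass to the limit in the sense of distributions and restrict to $\Gamma$, using Lemma~\ref{lem:weak}. This yields $\sigma(\kappa\cc-|\nabla u_0|\,P\nu\cdot\nu)\ge0$ on $\Gamma$. At the point $p$ this is (i).
\end{proof}

The rest of the section proves the converse. Dilating $\Omega_0$ by $t$ multiplies the boundary gradient by $t$, so we may assume that the inequality in (i) is strict. By Hopf's lemma we can choose $0<c_-<c_+$ such that
$$c_-<|\nabla u_0|<c_+\ \text{ on }\Gamma,\qquad \cc=c_+\ \text{ if }\sigma=1,\qquad \cc=c_-\ \text{ if }\sigma=-1 .$$
For $g\in(c_-,c_+)$ we set
$$\delta(g)=(g-c_-)(c_+-g),\qquad L(g)=\frac1{c_+-c_-}\log\frac{g-c_-}{c_+-g},$$
so that $L'=1/\delta$. Note that $g\to\cc$ when $\sigma L(g)\to+\infty$.

Fix a nonzero $\chi\in C_c^\infty((0,1)^{n-1})$ with $0\le\chi\le1$. The construction depends on a large integer $N$, a small number $\eta$, and a large integer $k_0$. Unless stated otherwise, $C$ depends only on $n,F,\Omega_0,c_\pm,\chi$.

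\subsection{The approximating domains}
Cover $\Gamma$, up to a null set, by finitely many disjoint relatively open \emph{patches}. In suitable orthonormal coordinates $(x',x_n)$, each patch is the graph of a function with gradient at most $\eta$ over an open set $U\subset\R^{n-1}$, and $\Omega_0$ lies above it. We identify the patch with $U$.

Let $r_k=N^{-k}$. A \emph{cube of generation $k$} is a set $Q=x_Q+[0,r_k)^{n-1}$ with $x_Q\in r_k\mathbb Z^{n-1}$. It is \emph{admissible} if $\overline Q\subset U$. In that case $p_Q\in\Gamma$ denotes the point over $x_Q$.

We shall define maps $\Phi_k=\mathrm{id}+H_k:\Gamma\to\R^n$ for $k\ge k_0$, with $H_{k_0}=0$ and $\|H_k\|_{C^1}\le\eta$. Extend $H_k$ to $\R^n$ by a fixed bounded linear operator. For small $\eta$ the extended $\Phi_k$ is a $2$-bi-Lipschitz diffeomorphism, and $\Omega_k=\Phi_k(\Omega_0)$ is a $C^2$ domain. Moreover, there is $\rho_0=\rho_0(\Omega_0)>0$ such that $\partial\Omega_k$ is a graph of slope at most $1/10$ in each ball of radius $\rho_0$ centered on it. We put
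$$u_k=u_{\Omega_k},\qquad \xi_k=\nabla u_k\circ\Phi_k,\qquad g_k=|\xi_k|,\qquad \delta_k=\delta(g_k).$$

Suppose $c_-<g_k<c_+$. Given numbers $s_Q\in\{0,1\}$, to be chosen in Section~\ref{sec:stop}, we define on each admissible cube $Q$ of generation $k$
$$
E_k(x')=s_Q\,\chi\Big(\frac{x'-x_Q}{r_k}\Big),\qquad
d_k(x')=\frac{r_{k+1}}{k}\,\frac{\delta_k(p_Q)}{g_k(p_Q)}\,E_k(x')\sin\frac{2\pi x_1}{r_{k+1}},
$$
and
$$D_k=d_k\,e_n,\qquad B_k(x')=E_k(x')\,\beta\Big(\frac{x_1}{r_{k+1}}\Big).$$
All these functions are zero elsewhere on $\Gamma$. We then set $H_{k+1}=H_k+D_k$. Clearly
\begin{equation}\label{dk}
|d_k|\le \frac{Cr_{k+1}}k,\qquad |\nabla d_k|\le\frac Ck,\qquad |D^2d_k|\le\frac C{k\,r_{k+1}},\qquad |D^2H_k|\le\frac C{k\,r_k}.
\end{equation}

\subsection{The inductive step}
Given $A>0$, we say that $(I_k)$ holds if $c_-<g_k<c_+$ and, for all $p,q\in\Gamma$ and $x\in\overline\Omega_k$,
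\begin{gather}
\big|u_k(x)-\xi_k(p)\cdot(x-\Phi_k(p))\big|\le A\,\frac{\delta_k(p)}{k}\,r_k^{-\alpha}\,|x-\Phi_k(p)|^{1+\alpha},\label{Ia}\\
\delta_k(q)\le2\,\delta_k(p)\big(1+|p-q|/r_k\big)^\alpha,\qquad\quad \delta_k(p)\ge k\,r_k .\label{Ib}
\end{gather}
Since $u_0\in C^{1,\alpha}(\overline\Omega_0)$ and $\delta(|\nabla u_0|)$ is continuous and positive on $\Gamma$, $(I_{k_0})$ holds for all large $k_0$.

\begin{prop}\label{prop:step}
There is $A>0$ with the following property. Let $\tau>0$. If $N$, $1/\eta$ and $k$ are large enough depending on $\tau$, if $(I_k)$ holds, and if $\|H_k\|_{C^1},\|H_{k+1}\|_{C^1}\le\eta$, then $(I_{k+1})$ holds and
\begin{equation}\label{increment}
\Big|L(g_{k+1})-L(g_k)-\frac{B_k}{k}\Big|\le\frac\tau k\qquad\text{on }\Gamma .
\end{equation}
\end{prop}

\begin{proof}
The constants $C$ below do not depend on $A$. We may assume that $AN^{-\alpha}\le1$ and that $A/k$ is small. Fix $p\in\Gamma$ and write
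$$r=r_k,\quad \varrho=r_{k+1},\quad m=\delta_k(p)/k,\quad \xi=\xi_k(p),\quad z=\Phi_k(p),\quad z'=\Phi_{k+1}(p).$$

\emph{Step 1: oscillation at scale $r$.} Let $|p-q|\le nr$. The domain $\Omega_k$ contains a ball of radius $r/C$ within distance $Cr$ of $z$. On this ball, by \eqref{Ia} and \eqref{Ib}, the affine functions attached to $p$ and $q$ differ by at most $CAmr$. Hence $|\xi_k(q)-\xi|\le CAm$, and so
\begin{equation}\label{osc}
\Big|\frac{g_k(q)}{g_k(p)}-1\Big|+\Big|\frac{\delta_k(q)}{\delta_k(p)}-1\Big|\le\frac{CA}k\qquad\text{if }|p-q|\le nr .
\end{equation}

\emph{Step 2: the difference $w=u_{k+1}-u_k$.} Let $G=1+c_++\max g_{k+1}$. By \eqref{gradmax}, $u_k$ and $u_{k+1}$ are $G$-Lipschitz on $\R^n$. By \eqref{Ib} and \eqref{dk},
\begin{equation}\label{Dk}
|D_k(q)|\le Cm\varrho\,(1+|p-q|/r)^\alpha,\qquad |D_k(q)|\le\varrho .
\end{equation}
A point $x\notin\Omega_k\cap\Omega_{k+1}$ either has $w(x)=0$ or lies on a segment $[\Phi_k(q),\Phi_{k+1}(q)]$. In the latter case $|w(x)|\le G|D_k(q)|$ and $|p-q|\le C(|x-z|+\varrho)$. Therefore
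\begin{equation}\label{w}
|w(x)|\le CGm\varrho\,\big(1+(|x-z|/r)^\alpha\big)
\end{equation}
outside $\Omega_k\cap\Omega_{k+1}$. Inside this set $w\in\mathcal S(0)$, so the maximum principle gives $|w|\le CGm\varrho\,r^{-\alpha}$ everywhere. In $\Omega_k\cap\Omega_{k+1}\cap B_{\rho_0}(z)$ we now compare $\pm w$ with
$$CGm\varrho\,\big(1+r^{-\alpha}\psi^{\alpha/\alpha_0}(x-z)\big),$$
where $\psi$ is the barrier in (P1), suitably rotated. It follows that \eqref{w} holds for all $x\in\R^n$.

\emph{Step 3: rescaling.} On $\widetilde\Omega=(\Omega_{k+1}-z')/\varrho$ define
$$V(y)=\frac{u_{k+1}(z'+\varrho y)-\varrho\,\xi\cdot y}{m\varrho}.$$
Then $V(0)=0$ and $m\nabla V(0)=\xi_{k+1}(p)-\xi$. Also $F(D^2V)=-\varrho/m$, and $\varrho/m\le1/N$ by \eqref{Ib}.

We combine \eqref{w}, \eqref{Dk} and \eqref{Ia}. At a point outside $\overline\Omega_k$ we apply \eqref{Ia} at the endpoint $\Phi_k(q)$ of its segment. The result is
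\begin{equation}\label{growth}
|V(y)|\le CG(1+|y|^\alpha)+CAN^{-\alpha}(1+|y|^{1+\alpha})\qquad\text{in }\widetilde\Omega .
\end{equation}
At a boundary point $y=(\Phi_{k+1}(q)-z')/\varrho$ we have $V(y)=-\xi\cdot y/m$, that is,
\begin{equation}\label{bdry}
V(y)=-\frac{\xi\cdot(D_k(q)-D_k(p))}{m\varrho}-\frac{\xi\cdot(\Phi_k(q)-z)}{m\varrho}.
\end{equation}
Since $u_k(\Phi_k(q))=0$, \eqref{Ia} bounds the last term by $CAN^{-\alpha}|y|^{1+\alpha}$. By \eqref{dk}, $\partial\widetilde\Omega\cap B_1$ is a graph with bounded $C^2$ norm. By \eqref{Ib}, the first term in \eqref{bdry} has bounded $C^2$ norm on this graph. Hence $|V(y)-\zeta\cdot y|\le C|y|^{1+\alpha}$ on $\partial\widetilde\Omega\cap B_1$, for some $|\zeta|\le C$.

Applying (P2) to a multiple of $V-\zeta\cdot y$, and using \eqref{growth} for $|y|\ge1$, we obtain
\begin{equation}\label{C1a}
|\nabla V(0)|\le CG,\qquad |V(y)-\nabla V(0)\cdot y|\le CG|y|^{1+\alpha}\quad\text{in }\widetilde\Omega .
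\end{equation}
In particular $g_{k+1}(p)\le c_++CG/k$. As $p$ is arbitrary, this gives $G\le C$ for large $k$.

\emph{Step 4: proof of $(I_{k+1})$.} By \eqref{C1a}, $|g_{k+1}-g_k|\le C\delta_k/k$. Since $\delta_k$ is comparable to the distance from $g_k$ to $\{c_-,c_+\}$, we get
$$c_-<g_{k+1}<c_+,\qquad |\delta_{k+1}/\delta_k-1|\le C/k .$$
Thus $\delta_{k+1}(p)/(k+1)\ge m/2\ge r_{k+1}$. Scaling back \eqref{C1a} gives \eqref{Ia} at level $k+1$, provided $A$ is twice the final constant in \eqref{C1a}. This fixes $A$.

It remains to check the first inequality in \eqref{Ib}. For $|p-q|\le r$ it follows from \eqref{osc}. For $|p-q|>r$ it follows from the same inequality at level $k$, because then $1+|p-q|/\varrho\ge\frac N2(1+|p-q|/r)$.

\emph{Step 5: proof of \eqref{increment}.} Let $e=\xi/|\xi|$. We have $g_{k+1}(p)-g_k(p)=m\,e\cdot\nabla V(0)+O(m^2)$, and therefore
$$L(g_{k+1}(p))-L(g_k(p))=\frac1k\,e\cdot\nabla V(0)+O(k^{-2}).$$
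So it suffices to show that $e\cdot\nabla V(0)-B_k(p)\to0$ along any sequence of configurations with $N,k\to\infty$ and $\eta\to0$.

We use the coordinates of the patch containing $p$. If there is no such patch, we take $e_n$ to be the normal to $\Gamma$ at $p$. Then $\widetilde\Omega\to\R^n_+$ and $e\to e_n$. Along a subsequence, $E_k(p)\to E\in[0,1]$ and $p_1/\varrho\to t$ modulo $1$.

The function $E_k$ is $(C/r)$-Lipschitz on $\Gamma$. Hence $E_k(q)\to E$ uniformly when $|p-q|/\varrho$ stays bounded. If $E=0$, the right-hand side of \eqref{bdry} tends to zero locally uniformly. If $E>0$, such points $q$ eventually lie in the same cube as $p$, and \eqref{osc} applies to $p_Q$. In both cases the boundary values of $V$ converge locally uniformly to
$$-E\big(\sin2\pi(t+y_1)-\sin2\pi t\big).$$
By \eqref{growth}, interior estimates and barriers at the boundary, a further subsequence of $V$ converges locally uniformly to a solution $V_\infty$ of $F(D^2V_\infty)=0$ in $\R^n_+$. It has these boundary values and satisfies $|V_\infty|\le C(1+|y|^\alpha)$. Since $E\ge0$, the function $EW$ solves the same equation. The Phragm\'en--Lindel\"of principle then gives
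$$V_\infty(y)=E\big(W(te_1+y)-W(te_1)\big).$$
Finally, \eqref{C1a} is uniform along the sequence, so $\nabla V(0)\to\nabla V_\infty(0)$. Therefore $e\cdot\nabla V(0)\to E\beta(t)=\lim B_k(p)$.
\end{proof}

\subsection{The stopping rule}\label{sec:stop}
We work in one patch. Let $\mathbb E_k$ denote averaging over the cubes of generation $k$.

\begin{lem}\label{lem:mart}
For $k\ge k_*$, let $f_k$ be a function on a cube of generation $k_*$. Suppose that $\mathbb E_kf_k=0$, that $|f_k|\le C/k$, and that
$$|f_k(x)-f_k(y)|\le\frac Ck\Big(\frac{|x-y|}{r_{k+1}}\Big)^\alpha$$
whenever $x,y$ lie in one cube of generation $k$. Put $S_k=\sum_{k_*\le l<k}f_l$ and $M_k=\mathbb E_kS_k$. Then $(M_k)$ is a martingale and
$$|S_k-M_k|+|M_{k+1}-M_k|\le C'/k,$$
where $C'$ depends only on $C$, $n$ and $\alpha$.
\end{lem}

\begin{proof}
We have $\mathbb E_kM_{k+1}=\mathbb E_k(S_k+f_k)=M_k$. The oscillation of $S_k$ on a cube of generation $k$ is at most a constant times $\sum_{l<k}l^{-1}2^{-\alpha(k-l-1)}$, which is $O(1/k)$. Both bounds follow.
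\end{proof}

Take $k_0=2^{j_0}$, and split the generations into blocks $I_j=\{k:2^j\le k<2^{j+1}\}$ with $j\ge j_0$. On each admissible cube of generation $2^j$ we apply Lemma~\ref{lem:mart} with $k_*=2^j$ and $f_k=\nabla d_k$. This is allowed by \eqref{dk} and because $d_k$ has compact support in each cube of generation $k$. Call the resulting functions $S_k^j$ and $M_k^j$. They depend only on the steps before $k$.

Let $K$ be a constant to be fixed below. For a cube $Q$ of generation $k\in I_j$, we set $s_Q=1$ if
\begin{itemize}
\item $Q$ is contained in an admissible cube of generation $2^j$, and
\item $|M^j_l|\le K2^{-j/2}$ on $Q$ for all $2^j\le l\le k$.
\end{itemize}
Otherwise we set $s_Q=0$. Let $s_k$ be the function equal to $s_Q$ on each cube $Q$ of generation $k$.

Where $s_k=1$ we have $|S^j_{k+1}|\le|M_k^j|+C/k$, and where $s_k=0$ we have $S^j_{k+1}=S^j_k$. Thus
\begin{equation}\label{slope}
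|S_k^j|\le(K+C)2^{-j/2}\qquad\text{for }2^j\le k\le2^{j+1}.
\end{equation}
On the other hand, within the block the martingale $M^j$ starts at zero and has $2^j$ increments of size at most $C2^{-j}$. By Doob's inequality, the set
$$G_j=\{s_k=1\ \text{for all }k\in I_j\}$$
fills a fraction at least $1-C/K^2$ of each admissible cube of generation $2^j$. We fix $K$ so that this fraction is at least $1/2$.

We can now choose the remaining parameters. The mean of $B_k$ over an admissible cube $Q$ of generation $k$ is $s_Q\bar B_N$, where
$$\bar B_N=\int\chi(x')\beta(Nx_1)\,dx'\longrightarrow\bar B=\int\chi\,dx'\int_0^1\beta\,dt\qquad\text{as }N\to\infty .$$
By Lemma~\ref{lem:drift}, $\sigma\bar B>0$. Take $\tau=|\bar B|/16$. Then take $N$ large and $\eta$ as small as we wish, so that Proposition~\ref{prop:step} applies and $\sigma\bar B_N\ge|\bar B|/2$. Finally, take $j_0$ so large that the proposition applies for $k\ge k_0$, that $(I_{k_0})$ holds, and that \eqref{dk} and \eqref{slope} force $\|H_k\|_{C^1}\le\eta$ at every step. By induction, the construction continues forever, and $(I_k)$ and \eqref{increment} hold for all $k\ge k_0$.

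\begin{lem}\label{lem:ae}
We have $g_k\to\cc$ almost everywhere on $\Gamma$.
\end{lem}

\begin{proof}
The admissible cubes of generations $2^j$, $j\ge j_0$, cover the patch. Fix one of them, of generation $2^{j_1}$. All its subcubes are admissible.

Lemma~\ref{lem:mart} applies to $f_k=(B_k-s_k\bar B_N)/k$. The corresponding martingale is bounded in $L^2$, so $\sum_kf_k$ converges a.e.

The set $G_j$ is a union of cubes of generation $2^{j+1}$, and $\mathbb E_{2^j}\mathbf 1_{G_j}\ge1/2$. By the strong law for bounded martingale differences,
$$\liminf_{J\to\infty}\frac1J\sum_{j_1\le j<J}\mathbf 1_{G_j}\ge\frac12\qquad\text{a.e.}$$
Since $\frac12\le\sum_{k\in I_j}\frac1k\le1$, summing \eqref{increment} gives, almost everywhere,
$$\liminf_{J\to\infty}\frac{\sigma L(g_{2^J})}{J}\ge\frac{|\bar B|}2\cdot\frac12\cdot\frac12-\tau=\frac{|\bar B|}{16}>0 .$$
By \eqref{increment} again, $L(g_k)$ varies by at most $C$ within each block. Hence $\sigma L(g_k)\to+\infty$ a.e.
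\end{proof}

\begin{proof}[Proof that {\rm(i)} implies {\rm(ii)}]
From now on constants may depend on the chosen parameters. By \eqref{dk} and \eqref{slope}, $H_k$ converges in $C^1$ to a map $H$ with
$$\|H\|_{C^1}\le\eta,\qquad |H-H_k|\le Cr_k/k,\qquad |\nabla(H-H_k)|\le Ck^{-1/2}.$$
Let $\Phi=\mathrm{id}+H$ and $\Omega=\Phi(\Omega_0)$. If $r_{k+1}<|p-q|\le r_k$, the last bound in \eqref{dk} gives
$$|\nabla H(p)-\nabla H(q)|\le Ck^{-1/2}\le C\big|\log|p-q|\big|^{-1/2}.$$
Thus $\Omega\in\mathscr C_{1/2}$.

The maximum principle gives $|u_{k+1}-u_k|\le C\max|D_k|\le Cr_{k+1}/k$. So $u_k$ converges uniformly to a function $u$ with $|u-u_k|\le Cr_k/k$. By stability $u=u_\Omega$, and by \eqref{gradmax} it is $c_+$-Lipschitz.

Let $z=\Phi(p)$, and let $x\in\Omega$ satisfy $r_{k+1}<|x-z|\le r_k$. Then $x$ lies within $Cr_k/k$ of $\overline\Omega_k$, and \eqref{Ia} yields
$$|u(x)-\xi_k(p)\cdot(x-z)|\le Cr_k/k\le C|x-z|/k .$$
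Moreover $\xi_k(p)/g_k(p)\to\nu(z)$ uniformly in $p$. Since $c_-<g_k<c_+$, it follows that $u$ is comparable to the distance from the boundary. By Lemma~\ref{lem:ae}, \eqref{pointwise} holds. Lemma~\ref{lem:weak} then gives \eqref{weak}. As $\eta$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

We will show that the Neumann condition holds at every boundary point. The boundary need not be Dini continuous at each point, but its flatness is summable over scales on average. This produces good points close to any given one.

The argument is local. Suppose that near a boundary point $\Omega=\{x_n>h(x')\}$, where $|\nabla h|\le1/10$ and $\nabla h$ has modulus of continuity $C|\log r|^{-\gamma}$. All points below lie in a smaller neighborhood of this point. Let $d=n-1$, let $\rho_j=\theta^j$ with $\theta$ as in (P3), and define
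$$b(x',r)=\frac1r\inf_{P\in\R^d}\ \sup_{|y'-x'|\le r}\big|h(y')-h(x')-P\cdot(y'-x')\big|,\qquad b_j(x')=b(x',\rho_j).$$

The next lemma rests on an estimate of Dorronsoro type \cite{Do}, whose short proof we include.

\begin{lem}\label{lem:beta}
As $k\to\infty$, we have $\displaystyle\rho_k^{-d}\int_{B_{\rho_k}(x_0')}\sum_{j\ge k}b_j\,dx'\to0$ uniformly in $x_0'$.
\end{lem}

\begin{proof}
By the assumption on $\gamma$, we can choose $p\ge2$ with $p>d$ and $\gamma>1-1/p$. We claim that for every $f\in C^1_c(\R^d)$ the corresponding numbers $b_j^f$ satisfy
\begin{equation}\label{LP}
\sum_j\|b^f_j\|_{L^p}^p\le C\|\nabla f\|_{L^p}^p .
\end{equation}
Let $f=\sum_if_i$ be a Littlewood--Paley decomposition. By the inequalities of Morrey and Bernstein, a function $\phi$ with spectrum in $B_{C2^i}$ satisfies
$$\Big\|\sup_{B_r(\cdot)}|\phi|\Big\|_{L^p}\le C(1+2^ir)^{d/p}\|\phi\|_{L^p}.$$
We bound $b^{f_i}(x',r)$ by $Cr^{-1}\sup_{B_r(x')}|f_i|$ if $2^ir\ge1$, and by $Cr\sup_{B_r(x')}|D^2f_i|$ otherwise. This gives
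$$\|b^f(\cdot,r)\|_{L^p}\le C\sum_i\min\{2^ir,(2^ir)^{-1}\}^{1-d/p}\;2^i\|f_i\|_{L^p}.$$
Since $p\ge2$, we have $\sum_i(2^i\|f_i\|_{L^p})^p\le C\|\nabla f\|_{L^p}^p$. Now \eqref{LP} follows from Schur's test.

Let $B$ be a ball of radius $\rho_l$. Subtract from $h$ its tangent affine function at the center, and multiply by a cutoff equal to one on $2B$ and supported in $4B$. The resulting $f$ satisfies $\|\nabla f\|_{L^p}^p\le Cl^{-\gamma p}|B|$, and $b_j^f=b_j$ on $B$ for $j\ge l$. By \eqref{LP} and H\"older's inequality,
$$\frac1{|B|}\int_B\sum_{l\le j<2l}b_j\,dx'\le C\,l^{1-1/p-\gamma}.$$
By a covering argument the same bound holds on larger balls. Summing over $l=k,2k,4k,\dots$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Let $u=u_\Omega$ and $z=(x',h(x'))$. Let $P_j$ attain the infimum in $b_j=b_j(x')$, and set
$$\ell_j(y)=y_n-z_n-P_j\cdot(y'-x'),\qquad \tilde b_j=b_j+b_{j+1}+\rho_j .$$
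Then $|\ell_j|\le b_j\rho_j$ on $\partial\Omega\cap B_{\rho_j}(z)$ and $|P_{j+1}-P_j|\le C\tilde b_j$. Moreover $\tilde b_j\to0$ and $P_j\to\nabla h(x')$, uniformly in $z$. Let $a_j$ attain the minimum in
$$e_j=\rho_j^{-1}\min_{a\in\R}\ \sup_{\Omega\cap B_{\rho_j}(z)}|u-a\ell_j| .$$

\emph{Step 1: a recurrence.} The function $v(y)=(u-a_j\ell_j)(z+\rho_jy)/\rho_j$ belongs to $\mathcal S(\rho_j)$. In $B_1$ it is bounded by $e_j$, and on the rescaled boundary it is bounded by $|a_j|b_j$. For large $j$ we can apply (P3), after a rotation, to $v$ divided by $e_j+\epsilon_0^{-1}(|a_j|b_j+\rho_j)$. Replacing $\ell_j$ by $\ell_{j+1}$ in the resulting estimate, we find
\begin{equation}\label{rec}
e_{j+1}\le\tfrac14e_j+C_0(1+|a_j|)\tilde b_j,\qquad |a_{j+1}-a_j|\le C_0\big(e_j+(1+|a_j|)\tilde b_j\big).
\end{equation}
The second inequality follows by comparing the two approximations of $u$ on $\Omega\cap B_{\rho_{j+1}}(z)$. We may assume $C_0\ge1$.

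\emph{Step 2: $\hat e_j=e_j/(1+|a_j|)$ tends to zero uniformly in $z$.} Fix $0<\mu<1/(4C_0)$, and let $j_\mu$ be such that \eqref{rec} holds and $C_0\tilde b_j\le\mu/8$ for $j\ge j_\mu$. If $\hat e_j\ge\mu$, then $e_{j+1}\le e_j/2$. If $\hat e_j\le\mu$, then $1+|a_{j+1}|\ge(1+|a_j|)/2$, and so
\begin{equation}\label{rec2}
\hat e_{j+1}\le\tfrac12\hat e_j+2C_0\tilde b_j\le\mu .
\end{equation}
Since $\hat e_j\le e_j$ and $e_{j_\mu}\le\|u\|_\infty/\rho_{j_\mu}$, the second case occurs after a bounded number of steps, and then it persists. This proves the claim. It also shows that the first inequality in \eqref{rec2} holds for all large $j$.

\emph{Step 3: conclusion.} Fix a boundary point $z_0$. Below, $o(1)$ tends to zero as $k\to\infty$, uniformly in $z_0$. By Lemmas~\ref{lem:weak}(1) and \ref{lem:beta}, there is $z\in\partial\Omega$ with $|z-z_0|\le\rho_k/2$ at which
$$\sum_{j\ge k}\tilde b_j=o(1)\qquad\text{and}\qquad \frac{u(z+ry)}r\to\cc\,(\nu(z)\cdot y)_+\ \text{ in }L^1_{\rm loc}\text{ as }r\to0 .$$
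At this point \eqref{rec2} gives $\sum_{j\ge k}\hat e_j=o(1)$. By \eqref{rec}, the numbers $1+|a_j|$ with $j\ge k$ are all comparable, and $a_j$ converges to a limit $a_\infty$ with
$$|a_k-a_\infty|+e_k\le o(1)(1+|a_\infty|).$$
Also $e_j\to0$ as $j\to\infty$. So $u|_{\overline\Omega}$ is differentiable at $z$ with gradient $a_\infty(-\nabla h(x'),1)$, and this vector must be $\cc\,\nu(z)$. In particular $|a_\infty|\le\cc$, and
$$\sup_{y\in\Omega\cap B_{\rho_k}(z)}|u(y)-\cc\,\nu(z)\cdot(y-z)|=o(\rho_k).$$
Since $\partial\Omega$ is $C^1$, the same estimate holds in $B_{\rho_k/2}(z_0)$ with $z$ replaced by $z_0$. Thus $u|_{\overline\Omega}$ is differentiable at every boundary point, with gradient $\cc\,\nu$.

It follows that $u$ is a viscosity solution of the one-phase problem \eqref{serrin}, and that it is as flat as we wish in small balls around each boundary point. Flat free boundaries of such solutions are $C^{1,\alpha}$, see \cite{DFS} and \cite[Theorem 1.5]{CV}. By Theorem~\ref{thm:smooth}, $\Omega$ is a ball.
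\end{proof}

\section{Extension to the Monge--Amp\`ere equation}\label{sec:MA}

Without uniform ellipticity, rigidity can fail in a simpler way. Consider in the plane the problem
\begin{equation}\label{MA}
\det D^2u=1\ \text{in }\Omega,\qquad u=0\ \text{on }\partial\Omega,\qquad |\nabla u|=\cc\ \text{on }\partial\Omega,
\end{equation}
with $u$ convex. The only smooth solutions are the discs of radius $\cc$ \cite{BNST}. The following result shows that the Neumann condition cannot be dropped at three points.

\begin{thm}\label{thm:MA}
Let $0<\rho<\cc$, and let $K\subset\overline{B_\rho}\subset\R^2$ be a closed convex polygon with nonempty interior. There are a strictly convex domain $\Omega$ with $K\subset\overline\Omega\subset\overline{B_\rho}$ and a convex Lipschitz function $u\in C^\infty(\Omega)$ satisfying the first two conditions in \eqref{MA}, such that $|\nabla u(x)|\to\cc$ as $x\to z$ for every $z\in\partial\Omega$ other than the vertices of $K$. The domain $\Omega$ is not a disc.
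\end{thm}

\begin{proof}
We adapt Beurling's method of minimal supersolutions \cite{Be}. For a bounded convex open set $D$, let $u_D$ be the convex solution of $\det D^2u=1$ with zero boundary values. It is smooth in $D$; for this and for the comparison principle see \cite{Fi}. By convexity, $u_D$ is $\cc$-Lipschitz if and only if $u_D\ge-\cc\dist(\cdot,\partial D)$.

Let $\mathcal F$ be the family of such sets $D$ that contain the interior of $K$ and for which $u_D$ is $\cc$-Lipschitz. It contains $B_\rho$. Let $\Omega$ be the interior of $\bigcap_{D\in\mathcal F}D$, and let $u=u_\Omega$. For each $D\in\mathcal F$, comparison gives $u\ge u_D\ge-\cc\dist(\cdot,\partial D)$ in $\Omega$. Taking the supremum over $D$, we see that $\Omega\in\mathcal F$. So $\Omega$ is the smallest element of $\mathcal F$.

\emph{Step 1: $\Omega$ is strictly convex.} Otherwise, in suitable coordinates, $[-2l,2l]\times\{0\}\subset\partial\Omega$ and $[-2l,2l]\times(0,t_0]\subset\Omega$. From $-\cc t\le u(\cdot,t)\le0$ and convexity we get $\int_{-l}^lu_{11}(x_1,t)\,dx_1\le2\cc t/l$. Since $u_{11}u_{22}\ge1$, the Cauchy--Schwarz inequality gives
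$$\int_{-l}^lu_{22}(x_1,t)\,dx_1\ge\frac{2l^3}{\cc\,t}.$$
This is not integrable at $t=0$, contradicting $|u_2|\le\cc$. In particular, $\partial\Omega$ meets $K$ only at vertices.

\emph{Step 2: the Neumann condition.} Suppose that $z\in\partial\Omega\setminus K$, that $x_j\to z$, and that $\nabla u(x_j)\to y$ with $g=|y|<\cc$. Then $0\ge u(x)\ge y\cdot(x-z)$ in $\Omega$, so $y\ne0$. Choose orthonormal coordinates $(t,s)$ centered at $z$ such that $y\cdot(x-z)=-gs$. Then $s\ge0$ and $u\ge-gs$ in $\overline\Omega$.

Fix $\mu>0$ with $g+\mu<\cc$. For small $\epsilon>0$ set
$$q=-(g+\mu)s+\frac{s^2}{2\epsilon}+\frac{\epsilon t^2}2+\frac{\epsilon\mu^2}4,\qquad T=\overline\Omega\cap\{s\le\epsilon\mu\}.$$
By Step 1, $T$ shrinks to $z$ as $\epsilon\to0$. So we may assume that $T\cap K=\emptyset$, and that $t^2<\mu^2/2$ and $|\nabla q|<\cc$ on $T$. On $T\cap\{s=\epsilon\mu\}$ we then have
$$q=-gs-\frac{\epsilon\mu^2}4+\frac{\epsilon t^2}2<u .$$
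Let $\tilde u=\max\{u,q\}$ in $T$ and $\tilde u=u$ elsewhere in $\overline\Omega$. This function is convex and $\cc$-Lipschitz. Since $\det D^2q=1$, it satisfies $\det D^2\tilde u\ge1$ in the Aleksandrov sense.

The convex set $D=\{\tilde u<0\}$ contains the interior of $K$, and $\tilde u=0$ on $\partial D$. By comparison, $u_D\ge\tilde u\ge-\cc\dist(\cdot,\partial D)$, so $D\in\mathcal F$. But $q(z)>0$, so $D$ is strictly smaller than $\Omega$. This contradiction proves that $|\nabla u(x)|\to\cc$ as $x\to z$.

Finally, on a disc contained in $B_\rho$ the boundary gradient is at most $\rho<\cc$. Hence $\Omega$ is not a disc.
\end{proof}

\end{document}
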